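# Phase Transitions and Universality for Randomized Dimension Reduction of Arbitrary Sets

Claude

*Autonomous unpublished manuscript*

**Abstract.** A random linear map embeds a subset of the sphere when its null space avoids that set. For spherically convex sets, the probability of this event has a phase transition in the embedding dimension, the transition occurs at the squared Gaussian width, and its location is universal. This paper establishes a counterpart to each statement for every compact set.

First, a Gaussian map always has a phase transition, and the window is as narrow as in the convex case. Second, the location is determined, up to absolute constants, by a version of Hausdorff content in which Gaussian width replaces diameter. Third, the location is the same, up to a vanishing fraction of the ambient dimension, for a large class of matrices with independent, continuously distributed entries. As a consequence, exact signal recovery has a universal phase transition for every continuous regularizer, convex or not.

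## 1. Overview of the Problem

This paper addresses the following question.

> **(Q)** How many random linear equations are needed before none of their solutions lies in a given set?

The question underlies randomized dimension reduction and the theory of exact signal recovery. It has a precise answer when the set is convex. We study it with no geometric assumption on the set.

### 1.1. Technical Setting

Let $\Omega$ be a nonempty compact subset of the unit sphere $\mathsf S^{D-1}$. A $d\times D$ matrix *hits* $\Omega$ if its null space meets $\Omega$, and *misses* $\Omega$ otherwise.

Let $\Gamma_d$ consist of the first $d$ rows of an infinite standard normal matrix with $D$ columns. Define
$$N(\Omega):=\min\{d:\Gamma_d\text{ misses }\Omega\},\qquad d_\star(\Omega):=\min\{d:\mathbb P\{\Gamma_d\text{ hits }\Omega\}\le \tfrac12\}.$$
Thus $d_\star$ is a median of $N$, and $1\le d_\star\le D$. The *Gaussian width* of a bounded set is $w(A):=\mathbb E\sup_{t\in A}g\cdot t$, with $g$ standard normal.

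### 1.2. The Role of Convexity

Gordon [Gor88] proved that slightly more than $w(\Omega)^2$ rows suffice to miss any set. For spherically convex sets, Amelunxen, Lotz, McCoy & Tropp [ALMT14] proved the converse and found the size of the transition window. Oymak & Tropp [OT18] extended both bounds to matrices with independent entries, with error $o(D)$.

The converse statements rest on conic integral geometry or on convex duality, and they are false without convexity. A fine finite net of the sphere has squared width near $D$, yet one Gaussian equation removes it. Hausdorff dimension does not repair the defect. The union of that net with a tiny cap has full dimension, and still $d_\star=1$.

### 1.3. Roadmap and Notation

Part I states three theorems, on the existence, the location, and the universality of the transition. Part II gives an application. Part III contains the proofs, and Part IV collects the background results.

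We write $B(y,r)$ for a closed Euclidean ball and $\sigma_{\min}(A;T):=\inf_{t\in T}\|At\|$. The letters $c,C$ denote positive constants that may change from line to line. They are absolute except in Section 9.

---

# Part I. Main Results

## 2. The Random Matrix Model

**Model 2.1 (Continuous Entries).** Fix $p>4$, $\nu\ge1$, and $b\in(0,\frac12]$. The entries of the matrix are independent, and each entry $X$ has these properties.

- **Standardization and symmetry.** $X$ is symmetric, with variance one.
- **Moments.** $\mathbb E|X|^p\le\nu^p$.
- **Fourier decay.** $|\mathbb Ee^{\mathrm ixX}|\le(1+x^2)^{-b}$ for all $x\in\mathbb R$.

The first two conditions define the model of [OT18]. A fixed standardized law satisfies the third, for some $b$, whenever its characteristic function decays like a power. This covers every density of bounded variation, including the normal, uniform, Laplace, and Student laws.

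**Example 2.2 (Some Continuity Is Necessary).** Let $\Omega$ contain one unit null vector of each $(D-1)\times D$ sign matrix. This set is finite, so $d_\star=1$. But a Rademacher matrix with $D-1$ rows always hits it.

## 3. A Phase Transition for Every Set

**Theorem I (Existence of the Transition).** *For every nonempty compact $\Omega\subset\mathsf S^{D-1}$ and every $\lambda>0$,*
$$\mathbb P\{|N(\Omega)-d_\star|\ge\lambda\}\le C\exp\left(\frac{-c\lambda^2}{\min\{d_\star,D-d_\star\}+\lambda}\right).$$

The order of the window cannot be improved, as circular cones show [ALMT14].

We prove a more general statement. Call a Borel family $\mathcal F$ of subspaces of $\mathbb R^D$ *hereditary* if it is closed under passing to subspaces, contains $\{0\}$, and omits $\mathbb R^D$. Theorem I holds for the first time $N$ at which the row space of $\Gamma_d$ leaves any such family. In other words, every monotone property of real subspaces has a sharp threshold.

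**Remark 3.1 (Prior Work).** For convex sets, this is the concentration of conic intrinsic volumes [ALMT14]; see [GNP17, HR22] for refinements. General threshold theorems for random subsets of a finite set appear in [BT87, FK96]. In that setting a monotone property can have a coarse threshold.

**Proof Strategy.** Rotation invariance lets us compare resampling one row with adding a little noise to every row. Borell's noise stability theorem then gives a lower bound on the influence of a row.

## 4. The Location of the Transition

**Definition 4.1 (Mesh Dimension).** The *mesh dimension* $\mathfrak m(\Omega)$ is the infimum of the numbers $m\ge1$ for which $\Omega$ has a countable cover by subsets $A_i$ with
$$\sum_i\big(w(A_i)/\sqrt m\big)^m\le1. \tag{4.1}$$

The trivial cover gives $\mathfrak m\le\max\{1,w(\Omega)^2\}$. Covers by small balls give $\mathfrak m\le\max\{1,\dim_H\Omega\}$.

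**Theorem II (Location of the Transition).** *For every nonempty compact $\Omega\subset\mathsf S^{D-1}$,*
$$c\,\mathfrak m(\Omega)\le d_\star(\Omega)\le C\,\mathfrak m(\Omega).$$

The constants do not depend on $D$. The lower bound is the substantial one. It says that whenever a random subspace misses a set, an estimate of Gordon's type and a union bound certify this, at the price of a constant factor in the codimension.

**Remark 4.2 (Prior Work).** The projection and slicing theorems of Marstrand and Mattila [Mat95] use Hausdorff dimension to decide whether the hitting probability is positive. They do not decide whether it is large. The form of Theorem II is modeled on the expectation threshold theorems of combinatorics [FKNP21, PP24], though the proof is different. The use of optimal couplings to study Gaussian suprema goes back to Fernique [Fer76].

**Proof Strategy.** If no good cover exists, duality produces a measure that gives little mass to sets of small width. We couple this measure optimally with a Gaussian vector and append random linear coordinates to each point. This operation preserves the hitting probability and converts width into separation between points. A second moment calculation gives a hitting probability of at least $c\,e^{-\varepsilon d}$, and Theorem I amplifies it.

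## 5. A Universality Law for Every Set

**Theorem III (Universality of the Transition).** *Fix the parameters of Model 2.1 and $\varepsilon\in(0,1)$. There is $D_0=D_0(p,\nu,b,\varepsilon)$ with the following property. Suppose that*

- *the ambient dimension $D\ge D_0$;*
- *$\Omega$ is a nonempty compact subset of $\mathsf S^{D-1}$;*
- *the $d\times D$ matrix $\Pi$ follows Model 2.1.*

*Then*
$$d\ge d_\star(\Omega)+\varepsilon D\quad\text{implies}\quad\mathbb P\{\Pi\text{ misses }\Omega\}\ge1-\varepsilon;\tag{a}$$
$$d\le d_\star(\Omega)-\varepsilon D\quad\text{implies}\quad\mathbb P\{\Pi\text{ hits }\Omega\}\ge1-\varepsilon.\tag{b}$$

**Remark 5.1 (Prior Work).** The convex case is [OT18, Thm. I]. For other sets, that theorem has no analogue of (b), and its version of (a) has $w(\Omega)^2$ in place of $d_\star$. Later work proves universality for the values of random optimization problems, including some nonconvex ones [MS22, HS23]. Methods from spin glass theory have been used to study such values; see, for example, [Sto23, CM26]. Information of this kind is at leading order. It cannot distinguish $\sigma_{\min}=0$ from $\sigma_{\min}=o(\sqrt D)$, and Example 2.2 shows that the distinction matters.

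**Proof Strategy.** An exact hit for one ensemble forces a near hit on a part of $\Omega$ with large Hausdorff content. Near hits transfer between ensembles. In the Gaussian ensemble, we delete a few rows and show that the image of a reference measure has a substantial smoothed density at the origin. This property transfers as well. Finally, that density is so regular that it would have to be tiny if the matrix missed $\Omega$.

**Extensions.** Theorem II is sharp only up to constants, and Theorem III has no rate. We do not know whether the window of Theorem I persists under Model 2.1.

---

# Part II. Application

## 6. Signal Recovery with an Arbitrary Regularizer

Let $f:\mathbb R^D\to\mathbb R$ be continuous, and let $\mathcal X\subset\mathbb R^D$ be closed. Say that $\Pi$ *recovers* $\mathcal X$ if each $x_0\in\mathcal X$ is the unique minimizer of $f$ on $\{x:\Pi x=\Pi x_0\}$. This happens exactly when $\Pi$ misses
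$$\Omega:=\Big\{\frac{x-x_0}{\|x-x_0\|}:x_0\in\mathcal X,\ x\ne x_0,\ f(x)\le f(x_0)\Big\}.$$
We exclude the trivial case where $\Omega$ is empty.

**Corollary 6.1 (Universal Recovery Thresholds).** *The number of Gaussian measurements needed to recover $\mathcal X$ concentrates as in Theorem I. Every matrix from Model 2.1 has the same threshold, in the sense of Theorem III.*

*Proof.* The set $\Omega$ is an increasing union of compact sets. Their hitting probabilities increase to those of $\Omega$, and their values of $d_\star$ eventually equal $d_\star(\Omega)$. Both theorems pass to the limit. ∎

Examples include $\ell_q$ minimization with $0<q<1$ and Schatten quasi-norm minimization, either for one signal or uniformly over a class. The same argument, applied to normalized secants, gives a universal threshold for $\Pi$ to be injective on an arbitrary closed set.

---

# Part III. Proofs

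## 7. Proof of Theorem I

Let $\mathcal F$ be hereditary, and let $p_k$ be the probability that the row space of $\Gamma_k$ belongs to $\mathcal F$. For Theorem I, take $\mathcal F=\{L:L^\perp\cap\Omega\neq\emptyset\}$.

**Lemma 7.1 (Theorem I: Averaged Projectors).** *Let $u$ be uniform on $\mathsf S^{k-1}$. Put $P_u=I-uu^*$ and $\rho=\|P_ue_1\|$. For every $j\ge1$, the operator $K=\mathbb EP_u^{\otimes j}$ satisfies $\|K\|\le\mathbb E\rho^j$.*

*Proof.* Let $A$ be a product of $r$ independent copies of $P_u$. Since $K$ is positive semidefinite,
$$\|K\|^r\le\operatorname{tr}K^r=\mathbb E(\operatorname{tr}A)^j\le k^j\,\mathbb E\|Ae_1\|^j=k^j(\mathbb E\rho^j)^r.$$
The last two steps use rotation invariance. Take $r$th roots, and let $r\to\infty$. ∎

**Proposition 7.2 (Theorem I: Influence of One Row).** *If $q_k:=\min\{p_k,1-p_k\}>0$, then*
$$p_{k-1}-p_k\ge c\,q_k\min\big\{1,\sqrt{\log(1/q_k)/k}\big\}.$$

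*Proof.* Let $f(\Gamma_k)$ be the indicator that the row space lies in $\mathcal F$. Let $\Gamma_k'$ result from resampling the last row. If $f(\Gamma_k)=1$ and $f(\Gamma_k')=0$, then the row space of $\Gamma_k'$ leaves $\mathcal F$ exactly at row $k$. Writing $E_u$ for conditional expectation given $P_u\Gamma_k$, we obtain
$$p_{k-1}-p_k\ge p_k-\langle f,E_{e_k}f\rangle.$$

The function $f$ is invariant under left rotations, so $\langle f,E_uf\rangle$ does not depend on $u$. On the $j$th Hermite component $f_j$, the operator $E_u$ acts as $(P_u\otimes I_D)^{\otimes j}$. Averaging over $u$ and using Lemma 7.1,
$$\langle f,E_{e_k}f\rangle\le\mathbb E\sum_{j\ge0}\rho^j\|f_j\|_2^2.$$
The sum is the noise stability of $f$ at correlation $\rho$.

Write $\rho=\cos\theta$, and let $a$ be the standard normal quantile of $p_k$. Borell's theorem (G4) gives
$$p_{k-1}-p_k\ge\frac{e^{-a^2/2}}{2\pi}\,\mathbb E\int_0^\theta e^{-(a^2/2)\tan^2(\phi/2)}\,d\phi\ge c\,e^{-a^2/2}\,\mathbb E\min\Big\{\theta,\frac1{1+|a|}\Big\}.$$
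Now $\theta\ge|u_1|\ge c/\sqrt k$ with probability at least $c$. Also $e^{-a^2/2}\ge cq_k(1+|a|)$ and $1+|a|\ge c\sqrt{\log(1/q_k)}$. The claim follows. ∎

*Proof of Theorem I.* Put $L_k=\log(1/q_k)$.

Suppose that $d>d_\star$ and $L_d<d$. For $d_\star<k\le d$, the proposition gives $L_k-L_{k-1}\ge c\sqrt{L_k/d}$. Hence $\sqrt{L_k}-\sqrt{L_{k-1}}\ge c/\sqrt d$. Summing,
$$p_d\le\exp\big(-c(d-d_\star)^2/d\big).\tag{7.1}$$
This bound also holds when $L_d\ge d$.

Suppose that $d<d_\star$ and $L_d<d_\star$. For $d<k<d_\star$, we have $L_{k-1}-L_k\ge c\sqrt{L_k/d_\star}$. Since $L_k\ge\log2$, it follows that $\sqrt{L_{k-1}}-\sqrt{L_k}\ge c/\sqrt{d_\star}$. Therefore
$$1-p_d\le\exp\big(-c(d_\star-d)^2/d_\star\big),$$
which again also holds when $L_d\ge d_\star$. This proves the theorem with $d_\star$ in place of the minimum.

Finally, the family $\{L:L^\perp\notin\mathcal F\}$ is hereditary, and its exit time has the law of $D+1-N$. Proposition 7.2 shows that at most one $p_k$ equals $1/2$, so the least median of this exit time is $D-d_\star$ or $D+1-d_\star$. Apply the bound just proved to this family. ∎

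## 8. Proof of Theorem II

### 8.1. The Upper Bound

We claim that every $A\subset\mathsf S^{D-1}$ satisfies
$$\mathbb P\{\Gamma_d\text{ hits }\overline A\}\le(C\rho)^{d/2},\qquad\rho:=w(A)/\sqrt d.\tag{8.1}$$
We may assume $0<\rho<1$. By Sudakov's inequality (G2), $\overline A$ is covered by $e^{Cd}$ balls $B(t_0,\rho)$ with unit centers. By (G1) and (G3), outside an event of probability $e^{-d/2\rho}$,
$$\sup_{t\in\overline A\cap B(t_0,\rho)}\|\Gamma_d(t-t_0)\|\le3\sqrt{\rho d}.$$
A hit in this ball then forces $\|\Gamma_dt_0\|\le3\sqrt{\rho d}$, which has probability at most $(C\rho)^{d/2}$. This proves (8.1).

Given a cover satisfying (4.1) and $d\ge2m$, the hitting probability is thus at most $(C\sqrt{m/d})^{d/2}$. Hence $d_\star\le C\mathfrak m$.

### 8.2. From Covers to Measures

**Lemma 8.1 (Theorem II: A Spread Measure).** *For each $L\ge1$ there is $C_L$ with the following property. If $M$ is a positive integer and $\mathfrak m(\Omega)>C_LM$, then $\Omega$ carries a probability measure with*
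$$\mu(A)\le\beta(A):=\big(w(A)/(L\sqrt M)\big)^M\quad\text{for all nonempty Borel }A\subset\Omega.\tag{8.2}$$

*Proof.* It is enough to satisfy (8.2) for relatively open sets. These constraints are weakly closed, so if they are infeasible, then finitely many of them are. Linear programming duality then gives sets $U_i$ and weights $c_i\ge0$ with
$$\sum_ic_i1_{U_i}\ge1\text{ on }\Omega,\qquad\sum_ic_i\beta(U_i)<1.$$
We round this fractional cover to an ordinary one.

Sets of width zero are points, and we keep them at no cost. Sets of width above $2L\sqrt M$ have total weight below $1/2$, and we discard them. For $j\ge0$, let *level $j$* consist of the sets with width in $(W_j/2,W_j]$, where $W_j=2^{1-j}L\sqrt M$. Its total weight is at most $2^{jM}$.

Let $\Omega_j$ be the set of points that receive weight at least $2^{-j-2}$ from level $j$. These sets cover the remaining points. After rescaling the weights, level $j$ is a fractional cover of $\Omega_j$ with weights $c_i'$ of total at most $N_j=2^{jM+j+2}$.

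Put $r_j=W_j/\sqrt M$. By (G2), an $r_j$-separated subset of $\Omega_j$ has at most $e^{CM}$ points in each level-$j$ set, so it has at most $N_je^{CM}$ points. Thus $\Omega_j$ is covered by this many pieces $A=\Omega_j\cap B(z,r_j)$. For $\theta>0$,
$$\sup_{t\in A}e^{\theta g\cdot(t-z)}\le\sum_ic_i'\sup_{t\in A\cap U_i}e^{\theta g\cdot(t-z)}.$$
Take expectations, apply (G1) and Jensen's inequality, and optimize $\theta$. The result is
$$w(A)\le W_j+r_j\sqrt{2\log N_j}\le CL\,2^{-j}\sqrt{(j+1)M}.$$
For $m=C_LM$, the sum in (4.1) is therefore at most
$$\sum_{j\ge0}e^{C(j+1)M}\Big(CL\,2^{-j}\sqrt{(j+1)/C_L}\Big)^{C_LM}.$$
This is at most one when $C_L$ is large, contrary to the hypothesis. ∎

### 8.3. An Optimal Coupling

Let $\mu$ satisfy (8.2). By (G6), there are a function $\varphi$ and a map $t(\cdot)$ such that, for standard normal $\xi$, the point $t(\xi)$ has law $\mu$ and almost surely maximizes $\xi\cdot t-\varphi(t)$ over $\Omega$.

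**Lemma 8.2 (Theorem II: Local Correlation).** *For every $z\in\mathbb R^D$ and all $r,\eta,\lambda>0$,*
$$\mathbb P\{t(\xi)\in B(z,r),\ \xi\cdot(t(\xi)-z)\le\eta\}\le\Big(\frac{\eta+r\lambda}{L\sqrt M}\Big)^M+e^{-\lambda^2/2}.$$

*Proof.* Assume that the ball has positive measure. The function
$$h(\xi)=\sup_{t\in\Omega\cap B(z,r)}\big[\xi\cdot(t-z)-\varphi(t)\big]$$
is finite and $r$-Lipschitz. Let $\bar h$ be its mean, and put
$$S=\{t\in\Omega\cap B(z,r):\varphi(t)\le\eta+r\lambda-\bar h\}.$$
If $S$ is nonempty, then restricting the supremum to $S$ gives $\bar h\ge w(S)-(\eta+r\lambda-\bar h)$. That is, $w(S)\le\eta+r\lambda$.

On the event in the lemma, the supremum is attained at $t(\xi)$. Hence either $h(\xi)<\bar h-r\lambda$ or $t(\xi)\in S$. Apply (G1) and (8.2). ∎

### 8.4. Lifting the Set

From now on, $M$ and $L$ exceed large absolute constants. Take an $M\times D$ standard normal matrix $\Xi$, a uniform vector $u\in\mathsf S^{M-1}$, and a standard normal vector $\omega\in\mathbb R^D$, all independent. Define
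$$\xi=(\Xi^*u+\omega)/\sqrt2,\qquad t=t(\xi),\qquad x=\big(t,\ \Xi t/\sqrt M\big)\in\mathbb R^{D+M}.$$
Write $\Xi=u\xi^*/\sqrt2+\Xi^\perp$. Given $u$, the matrix $\Xi^\perp$ is independent of $\xi$, and $\Xi^\perp v$ is a centered normal vector with covariance at most $\|v\|^2I$.

Fix a small absolute constant $R_0$. For dyadic $R\le R_0$, call a point $s\in\Omega$ *$R$-heavy* if $\mu(B(s,R))>R^{M/8}$, and *$R$-light* otherwise. A maximal packing covers the heavy points by at most $R^{-M/8}$ balls $B(z,2R)$, with centers in a set $Z_R$.

Call the sample *good* if both of the following hold.

1. $\xi\cdot t\ge\sqrt{LM}$ and $\|\Xi^\perp t\|\le2\sqrt M$.
2. For every $R$ and every $z\in Z_R$ with $t\in B(z,2R)$, we have $\xi\cdot(t-z)\ge\sqrt{RM}$ and $\|\Xi^\perp(t-z)\|\le R^{3/4}\sqrt M$.

For condition 1, use Lemma 8.2 with $z=0$, $r=1$, and $\lambda=\sqrt M$. For condition 2, use it with $\lambda=\sqrt{M/R}$. The probability that condition 2 fails is at most
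$$\sum_RR^{-M/8}\big[(3\sqrt R)^M+e^{-M/2R}+e^{-cM/\sqrt R}\big].$$
Thus a sample is good with probability at least $1/2$. Writing $\hat x=x/\|x\|$, condition 1 gives
$$\|x\|\ge c\sqrt L,\qquad\|\hat x-(0,u)\|\le6/\|x\|.\tag{8.3}$$

Draw a second sample $x'$ using the same $\Xi$ and fresh $(u',\omega')$. Let $S$ be the sine of the angle between $x$ and $x'$, and let $\mathcal G$ be the event that both samples are good.

**Lemma 8.3 (Theorem II: Small Angles).** *For all $\delta>0$, we have $\mathbb P\{\mathcal G,\ S\le\delta\}\le(C\delta)^{M/96}$, with $C$ independent of $L$.*

*Proof.* It suffices to treat $\delta=R^4$ with $R\le R_0$ dyadic. For one choice of sign, $\|\hat x\mp\hat x'\|\le2R^4$.

*Long vectors.* If $\|x\|,\|x'\|\ge R^{-1/2}$, then (8.3) gives $\|u\mp u'\|\le C\sqrt R$. This has probability at most $(C\sqrt R)^{M-1}$.

Otherwise, comparing the lengths of the first blocks of $\hat x$ and $\hat x'$ gives $\big|\|x\|^{-1}-\|x'\|^{-1}\big|\le2R^4$. Both norms are then at most $2R^{-1/2}$, and $\|x\mp x'\|\le R^2$. We split this event in two.

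*A heavy point.* Suppose that $t$ is $R$-heavy, and choose $z\in Z_R$ with $t\in B(z,2R)$. By condition 2,
$$\|\alpha u-\Xi(\pm t'-z)/\sqrt M\|\le2R^{3/4}\quad\text{for some }\alpha\ge\sqrt{R/2}.$$
For fixed $z$ and sign, this confines $u$ to a cap of radius $CR^{1/4}$ whose center is independent of $u$. The probability is at most $R^{-M/8}(CR^{1/4})^{M-1}$. The same bound holds when $t'$ is heavy.

*Two light points.* The kernel $\kappa(s,s')=\exp(-M\|s-s'\|^2/R^4)$ has the form $\int F_y(s)F_y(s')\,dy$, where $F_y(s)$ is a positive multiple of $\exp(-2M\|s-y\|^2/R^4)$. Put
$$f_y(\xi)=F_y(t(\xi))\,1\{t(\xi)\text{ is }R\text{-light}\}.$$
Then
$$\int\|f_y\|_2^2\,dy\le1,\qquad\int\|f_y\|_1^2\,dy\le R^{M/8}+e^{-M/R^2}\le2R^{M/8}.$$
Given $u,u'$, the vectors $\xi,\xi'$ have correlation $u\cdot u'/2$. Hypercontractivity (G5) and Hölder's inequality yield
$$\mathbb E\big[\kappa(t,\pm t');\text{ both light}\big]\le\int\|f_y\|_{3/2}^2\,dy\le\int\|f_y\|_1^{2/3}\|f_y\|_2^{4/3}\,dy\le2R^{M/24}.$$
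For the minus sign we used $F_y(-s)=F_{-y}(s)$ and Cauchy–Schwarz. On our event $\kappa(t,\pm t')\ge e^{-M}$, so its probability is at most $(CR)^{M/24}$. Add the three bounds. ∎

### 8.5. The Lower Bound

We use the classical energy method. Let $\vartheta$ be a finite measure on a compact subset $K$ of a unit sphere, and let $G$ be a standard normal matrix with $d$ rows. Then
$$\mathbb P\{G\text{ hits }K\}\ge\vartheta(K)^2\Big/\iint\sin^{-d}\angle(y,y')\,d\vartheta\,d\vartheta.\tag{8.4}$$
Indeed, $Z_\tau=(1+1/\tau)^{d/2}\int e^{-\|Gy\|^2/2\tau}\,d\vartheta$ has mean $\vartheta(K)$, and its second moment is at most the double integral. When $G$ misses $K$, we have $Z_\tau\to0$ as $\tau\to0$. Uniform integrability and Cauchy–Schwarz give (8.4).

Fix a small absolute $\varepsilon>0$, and then a large $L=L(\varepsilon)$. On $\mathcal G$, (8.3) shows that $S\ge e^{-\varepsilon}$ unless $|u\cdot u'|\ge c\sqrt\varepsilon$. The exception has probability at most $2e^{-c\varepsilon M}$. With Lemma 8.3 and a small absolute $\delta_0$, we get
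$$\mathbb E[S^{-d};\mathcal G]\le e^{\varepsilon d}+2\delta_0^{-d}e^{-c\varepsilon M}+\sum_{j\ge1}(2^j/\delta_0)^d\,2^{-jM/96}\le2e^{\varepsilon d}$$
for $d=\lfloor c_\varepsilon M\rfloor$ and large $M$.

Condition on $\Xi$, and apply (8.4) to the law of $\hat x$ restricted to good samples. Averaging by Cauchy–Schwarz, the matrix $G=[G_1\ G_2]$ annihilates some point $(t,\Xi t/\sqrt M)$ with $t\in\Omega$ with probability at least $e^{-\varepsilon d}/8$.

Equivalently, $G_1+G_2\Xi/\sqrt M$ hits $\Omega$. This matrix has full rank and is invariant in law under right rotations, so its null space has the same law as that of $\Gamma_d$. Hence $p_d\ge e^{-\varepsilon d}/8$.

If $d_\star\le d/2$, this contradicts (7.1) once $\varepsilon$ is small and $M$ is large. We conclude that $\mathfrak m>C_LM$ implies $d_\star\ge cM$ for all large $M$. Bounded values of $\mathfrak m$ are covered by $d_\star\ge1$. ∎

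## 9. Proof of Theorem III

The theorem follows from a comparison between any two ensembles.

**Proposition 9.1 (Theorem III: Transfer of Exact Hits).** *Fix $\varepsilon\in(0,1/10)$ and $\alpha>0$. Let $5\varepsilon D\le m\le2D$ and $d=\lfloor m-3\varepsilon D\rfloor$. Let $\Pi$ and $\Pi'$ follow Model 2.1, with $m$ and $d$ rows. If $\mathbb P\{\Pi\text{ hits }\Omega\}\ge\alpha$, then $\mathbb P\{\Pi'\text{ hits }\Omega\}\ge1-o(1)$ as $D\to\infty$, uniformly over $\Omega$ and the matrices.*

To deduce Theorem III with $6\varepsilon$ in place of $\varepsilon$, argue as follows. For (b), take $\Pi=\Gamma_{d_\star-1}$, and note that deleting rows preserves a hit. For (a), apply the proposition to the first $\lceil d_\star+6\varepsilon D\rceil$ rows, with $\Pi'$ Gaussian. A hitting probability of at least $\varepsilon$ would contradict the definition of $d_\star$.

In this section, constants may depend on $\varepsilon$, $\alpha$, and the model parameters. Dependence on a scale $\delta$ is shown by a subscript. All scales are fixed before $D\to\infty$.

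### 9.1. Universality of Near Hits

**Lemma 9.2 (Theorem III: Near Hits).** *Let $\Pi$ follow Model 2.1 with $k\in[\varepsilon D,2D]$ rows. Uniformly over nonempty compact $T\subset\mathsf S^{D-1}$,*
$$\sigma_{\min}(\Pi;T)=\mathbb E\sigma_{\min}(\Gamma_k;T)+o(\sqrt D)\quad\text{in probability}.$$

*Proof.* We use the estimates of Oymak & Tropp, in the notation of Fact A.3. They reduce the problem to evaluating $\min_J\mathbb E\sigma^2_{\min}(\Psi;T_J)$ up to $o(D)$.

The singular values of both $\Phi_J$ and $\Gamma_J$ are $\sqrt k+o(\sqrt D)$. By polar decomposition, there is an orthogonal matrix $O$, depending only on these two blocks, with $\mathbb E\|O\Phi_J-\Gamma_J\|^2=o(D)$. The matrix $[\Gamma_J\ \ O\Gamma_{J^c}]$ is standard normal, and $\sigma_{\min}(O\Psi;T_J)=\sigma_{\min}(\Psi;T_J)$. Hence
$$\mathbb E\sigma^2_{\min}(\Psi;T_J)=\mathbb E\sigma^2_{\min}(\Gamma;T_J)+o(D).$$
There are $e^{o(D)}$ sets $T_J$, and they cover $T$. By (G1), the minimum of the right side over $J$ is $(\mathbb E\sigma_{\min}(\Gamma;T))^2+o(D)$. ∎

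### 9.2. Removing Nearly Sparse Vectors

Let $\Delta_q(v)$ be the distance from $v$ to the $q$-sparse vectors. Following Rudelson & Vershynin [RV08], we separate off the compressible part of the sphere.

Choose $\eta\le\varepsilon/10$ small, and put $q=\lfloor\eta D\rfloor$. The set $\{t\in\mathsf S^{D-1}:\Delta_{2q}(t)\le\eta\}$ has width at most $C\sqrt{\eta\log(1/\eta)D}\le\sqrt{\varepsilon D}$. By (G3) and Lemma 9.2, $\Pi$ misses it with probability $1-o(1)$. After halving $\alpha$, we may assume that $\Delta_{2q}\ge\eta$ on $\Omega$.

Each of the $q$ largest coordinates of $v$ has square at least $\Delta_q(v)^2/D$. So every row $a$ of either matrix satisfies
$$|\mathbb Ee^{\mathrm ia\cdot v}|\le\big(1+\Delta_q(v)^2/D\big)^{-bq}.\tag{9.1}$$
By Fourier inversion, $a\cdot t$ has density at most $C$ for $t\in\Omega$. Consequently,
$$\mathbb P\{\|\Pi t\|\le r\sqrt D\}\le(Cr)^m.\tag{9.2}$$

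### 9.3. A Reference Measure

Put $s=m-\varepsilon D$. For a finite measure $\mu$ on $\Omega$, define
$$Z(k,r)=r^{-k}\int e^{-\|\Gamma_kt\|^2/2r^2}\,d\mu(t),\qquad H(k,r)=\mathbb E\log Z(k,r).$$
By Jensen's inequality, $H(k,r)$ is nonincreasing in $k$ and at most $\log\mu(\Omega)$.

**Lemma 9.3 (Theorem III: Reference Measure).** *There is a constant $K$ with the following property. For each dyadic $\delta_0<1$ there is $\delta_1>0$ such that, for large $D$, some $\delta\in[\delta_1,\delta_0]$ and some measure $\mu$ on $\Omega$ satisfy*
$$\delta^m\le\mu(\Omega)\le(3/\delta)^D,\qquad H(m,\delta)\ge-KD,$$
$$\mu(B(y,R))\le e^{KD}R^s\quad\text{for all }y\text{ and all }R\le\delta^{1-\varepsilon}.\tag{9.3}$$

*Proof.* Let $\mathcal H^s$ be the content defined in Fact A.2. Call $t\in\Omega$ *$\delta$-rich* if $\mathcal H^s(\Omega\cap B(t,\delta))\ge(\delta/8)^s$. Let $\Omega_0$ be the set of points that are rich at no dyadic scale in $[\delta_1,\delta_0]$.

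Cover $\Omega_0$ by at most $(3/\delta_0)^D$ balls of radius $\delta_0$ centered in $\Omega_0$. Any such ball of dyadic radius $\delta\ge\delta_1$ can be replaced by balls with $\sum r_i^s<(\delta/8)^s$. Recentering these in $\Omega_0$ and rounding to dyadic radii multiplies each radius by at most four. So the replacement at least halves the radii and does not increase $\sum r_i^s$.

After finitely many rounds, all radii are below $\delta_1$. Then
$$\sum_ir_i^m\le\delta_1^{\varepsilon D}(3/\delta_0)^D.$$

By (G7), $\|\Pi\|\le C\sqrt D$ with probability at least $1-\alpha/4$. Choose $\delta_1$ small. By (9.2), the probability that this norm bound holds and $\Pi$ hits one of the balls is $o(1)$.

Let $\mathcal N_\delta$ be a maximal $\delta$-separated set of $\delta$-rich points. There are boundedly many scales. For one of them, $\sigma_{\min}(\Pi;\mathcal N_\delta)\le C\delta\sqrt D$ with probability bounded away from zero. Lemma 9.2 gives
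$$\mathbb E\sigma_{\min}(\Gamma_m;\mathcal N_\delta)\le2C\delta\sqrt D.$$

For $z\in\mathcal N_\delta$, Fact A.2 supplies a probability measure $\mu_z$ on $\Omega\cap B(z,\delta)$ with $\mu_z(B(y,R))\le C^D(R/\delta)^s$. Set
$$\mu=\delta^m\sum_{z\in\mathcal N_\delta}\mu_z.$$
A ball of radius $R$ meets at most $(C\max\{1,R/\delta\})^D$ of the supports. This gives (9.3), separately for $R\le\delta$ and for $\delta\le R\le\delta^{1-\varepsilon}$. Finally,
$$H(m,\delta)\ge-\frac1{2\delta^2}\mathbb E\big(\sigma_{\min}(\Gamma_m;\mathcal N_\delta)+\delta\|\Gamma_m\|\big)^2\ge-KD.\qquad∎$$

We now fix $\delta_0$ small in terms of $K$ and $\varepsilon$.

### 9.4. Refining the Precision

The important feature of the next estimate is that its right side does not depend on $r_1$.

**Lemma 9.4 (Theorem III: Refinement).** *For every fixed $r_1\in(0,\delta)$ and all large $D$, we have $H(d,r_1)\ge-(K+1)D$.*

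*Proof.* We first establish a differential inequality. Suppose that $r\in[r_1,\delta]$, $1\le k\le m-2\varepsilon D$, and $H(k,r)\ge-(K+2)D$. We claim that
$$r\,\partial_rH(k,r)\le4Dr^{\varepsilon/2}\big[H(k-1,r)-H(k,r)+\log(1/r)\big]+o(D).\tag{9.4}$$

Let $\pi$ be the probability measure proportional to $e^{-\|\Gamma_{k-1}t\|^2/2r^2}\mu(dt)$, and let $g$ be the last row. Put
$$A=\int e^{-(g\cdot t)^2/2r^2}\,d\pi,\qquad A_2=\int\frac{(g\cdot t)^2}{r^2}e^{-(g\cdot t)^2/2r^2}\,d\pi.$$
By symmetry among the rows, $r\,\partial_rH=k(\mathbb E[A_2/A]-1)$. The bracket in (9.4) equals $\mathbb E\log(1/A)$.

Both $A_2/A$ and $\log(1/A)$ lie between $0$ and $r^{-2}\int(g\cdot t)^2d\pi$, by the inequalities of Chebyshev and Jensen. They are therefore bounded in $L^2$, uniformly in $D$. The Efron–Stein inequality also gives
$$\operatorname{Var}\log Z(j,r)=O(D)\quad\text{for }j\le2D.\tag{9.5}$$

Put $R=r^{1-\varepsilon/4}$. With probability $1-o(1)$, we have $Z(k-1,r)\ge e^{-(K+3)D}$. On that event, (9.3) and $s-k\ge\varepsilon D$ give
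$$\sup_y\pi(B(y,2R))\le C^DR^sr^{-k}\le C^Dr^{\varepsilon D/2}\le e^{-D}.\tag{9.6}$$

Let $V$ be spanned by the top $\lceil\sqrt D\rceil$ eigenvectors of $\int tt^*d\pi$. The other eigenvalues are at most $D^{-1/2}$. For Lipschitz $h$, the gradient of $\int h(g\cdot t)\,d\pi$ in the directions $V^\perp$ therefore has squared norm at most $\|h'\|_\infty^2D^{-1/2}$. By the Poincaré inequality, $A$ and $A_2$ are within $o(1)$ in probability of their conditional means $\bar A,\bar A_2$ given $\pi$ and $g_V$. This is a form of the principle that typical projections are Gaussian [DF84].

Given $g_V$, the variable $g\cdot t$ is normal with mean $a=g_V\cdot t$ and variance $v=\operatorname{dist}^2(t,V)$. Its contributions to $\bar A$ and $\bar A_2$ are
$$\omega=\frac r{\sqrt{r^2+v}}\,e^{-a^2/2(r^2+v)}\qquad\text{and}\qquad\omega\Big[\frac v{r^2+v}+\frac{r^2a^2}{(r^2+v)^2}\Big]\le\omega+\frac{2r^2}v\,\omega\log\frac1\omega.$$
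The unit vectors with $v\le R^2$ are covered by $e^{o(D)}$ balls of radius $2R$. By (9.6), they have $\pi$-measure $o(1)$. Concavity of $\omega\log(1/\omega)$ now gives
$$\bar A_2\le\bar A+2r^{\varepsilon/2}\bar A\log(1/\bar A)+o(1).$$
The $L^2$ bounds show that $1/A$ is tight and allow us to pass to expectations. This proves (9.4).

To use the claim, start at $k=\lfloor m-2\varepsilon D\rfloor$ and $r=\delta$, where $H\ge-KD$. Decrease $r$ continuously to $r_1$, and delete a row whenever
$$H(k-1,r)-H(k,r)\ge r^{-\varepsilon/4}.$$
Between deletions, (9.4) gives $r\,\partial_rH\le8Dr^{\varepsilon/4}+o(D)$. The total decrease of $H$ is thus at most $32\varepsilon^{-1}\delta^{\varepsilon/4}D+o(D)\le D$. In particular, the hypothesis of (9.4) remains in force.

Each deletion raises $H$ by at least $\delta^{-\varepsilon/4}$, while $H\le D\log(3/\delta)$. The number of deletions is therefore at most
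$$\delta^{\varepsilon/4}\big(K+1+\log(3/\delta)\big)D\le\varepsilon D/2.$$
The process ends with $k\ge d$. Monotonicity in $k$ completes the proof. ∎

### 9.5. Transferring the Density

Define the smoothed density of the image of $\mu$ under $\Pi'$, evaluated at the origin:
$$U(\tau)=(2\pi\tau)^{-d/2}\int e^{-\|\Pi't\|^2/2\tau}\,d\mu(t).$$

**Lemma 9.5 (Theorem III: The Density Is Large).** *Fix $r$ small in terms of $\delta$. Put $\lambda=\sqrt{6\log(1/r)}$ and $\rho=\lambda r$. With probability $1-o(1)$, we have $U(\rho^2)\ge C_\delta^{-D}\lambda^{-d}$.*

*Proof.* Let $\bar\mu=\mu/\mu(\Omega)$. Lemma 9.4 and (9.5) show that, with probability $1-o(1)$,
$$\int e^{-\|\Gamma_dt\|^2/2r^2}\,d\bar\mu\ge2\theta,\qquad\theta:=C_\delta^{-D}r^d.$$
Points with $\|\Gamma_dt\|>\rho\sqrt D$ contribute at most $r^{3D}\le\theta$. Hence $\bar\mu\{\|\Gamma_dt\|\le\rho\sqrt D\}\ge\theta$.

Let $T$ consist of $\lceil D/\theta\rceil$ independent samples from $\bar\mu$. Then $\sigma_{\min}(\Gamma_d;T)\le\rho\sqrt D$ with probability $1-o(1)$. Lemma 9.2, applied conditionally on $T$, gives $\sigma_{\min}(\Pi';T)\le2\rho\sqrt D$ with probability $1-o(1)$.

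Given any $\Pi'$ for which $\bar\mu\{\|\Pi't\|\le2\rho\sqrt D\}<\theta/D^2$, this last event has conditional probability at most $2/D$. So the measure of that set is at least $\theta/D^2$ with probability $1-o(1)$. Insert this bound into the definition of $U$. ∎

### 9.6. From a Large Density to an Exact Hit

The Fourier method for the regularity of projected measures is classical [Mat95, PS00]. We need it at an order of differentiation proportional to the dimension.

**Lemma 9.6 (Theorem III: A Miss Makes the Density Small).** *Let $\ell=\lfloor bq/4\rfloor$. For every $\tau>0$,*
$$\mathbb E\big[U(\tau);\ \Pi'\text{ misses }\Omega\big]\le C_\delta^D\,\tau^\ell.$$

*Proof.* Write $U(\tau)=(2\pi)^{-d}\iint e^{-\tau\|\xi\|^2/2}e^{\mathrm i\xi\cdot\Pi't}\,d\xi\,d\mu(t)$. Differentiate $\ell$ times and use (9.1). For every $\tau>0$,
$$\mathbb E|U^{(\ell)}(\tau)|^2\le\iint I(t,t')\,d\mu\,d\mu,$$
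where
$$I(t,t')=\int_{\mathbb R^{2d}}\big(\|\xi\|^2+\|\xi'\|^2\big)^{2\ell}\prod_{i=1}^d\Big(1+\frac{\Delta_q(\xi_it+\xi_i't')^2}D\Big)^{-bq}d\xi\,d\xi'.$$

Let $h=\min_a\Delta_q(t'-at)\le1$, attained at $a$. We use the inequality $\Delta_{2q}(v+v')\le\Delta_q(v)+\Delta_q(v')$, together with $\Delta_{2q}(t)\ge\eta$. First, it gives $|a|\le2/\eta$. Second, with $\zeta_i=\xi_i+a\xi_i'$,
$$\Delta_q(\xi_it+\xi_i't')\ge\max\{h|\xi_i'|,\ \eta|\zeta_i|-h|\xi_i'|\}\ge c\|y_i\|,\qquad y_i:=(\zeta_i,h\xi_i').$$
Change variables to $y$, and note that $\|y\|^2\le(D/c^2)\prod_i(1+c^2\|y_i\|^2/D)$. Since $bq-2\ell\ge cD$,
$$I(t,t')\le C^DD^{2\ell}h^{-d-4\ell}\prod_{i=1}^d\int_{\mathbb R^2}\Big(1+\frac{c^2\|y_i\|^2}D\Big)^{2\ell-bq}dy_i\le C^DD^{2\ell}h^{-d-4\ell}.$$

For fixed $t$, the set $\{t':h\le h_0\}$ lies within $h_0$ of a union of at most $2^D$ subspaces of dimension at most $q+1$. Lemma 9.3 gives $\mu(B(y,R))\le C_\delta^DR^s$ for all $R$. Covering these subspaces by balls, we find
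$$\mu\{t':h\le h_0\}\le C_\delta^Dh_0^{s-q-1}.$$
Since $s-d\ge2\varepsilon D$ and $4\ell\le q\le\varepsilon D/10$, this exponent exceeds $d+4\ell+1$. Therefore
$$\sup_{\tau>0}\|U^{(\ell)}(\tau)\|_{L^2}\le C_\delta^DD^\ell.$$

If $\Pi'$ misses the compact set $\Omega$, then $\|\Pi't\|$ is bounded away from zero on $\Omega$. Thus $U$ and all its derivatives vanish as $\tau\downarrow0$. Taylor's formula with integral remainder bounds the expectation in the lemma by $\tau^\ell C_\delta^DD^\ell/\ell!$. Finally, $D^\ell/\ell!\le e^D$. ∎

*Proof of Proposition 9.1.* Lemmas 9.5 and 9.6, with Markov's inequality, give
$$\mathbb P\{\Pi'\text{ misses }\Omega\}\le o(1)+C_\delta^D\,\lambda^{2D}(\lambda r)^{2\ell}.$$
Here $\ell\ge cD$, the constant $C_\delta$ does not depend on $r$, and $\lambda$ grows only like $\sqrt{\log(1/r)}$. For a sufficiently small fixed $r$, the last term is at most $2^{-D}$. ∎

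---

# Part IV. Back Matter

## Appendix A. Background Results

**Fact A.1 (Standard Tools).** Let $g$ be a standard normal vector.

- **(G1) Concentration** [LT91]. If $f$ is $r$-Lipschitz, then $\mathbb Ee^{\theta(f(g)-\mathbb Ef(g))}\le e^{\theta^2r^2/2}$ for all $\theta\in\mathbb R$. Also $\operatorname{Var}f(g)\le\mathbb E\|\nabla f(g)\|^2$.
- **(G2) Sudakov** [LT91]. An $r$-separated subset of $A$ has at most $\exp(Cw(A)^2/r^2)$ points.
- **(G3) Chevet–Gordon** [Gor88, LT91]. If $A\subset B(0,r)$, then $\mathbb E\sup_{t\in A}\|\Gamma_dt\|\le w(A)+r\sqrt d$. If $A\subset\mathsf S^{D-1}$, then $\mathbb E\sigma_{\min}(\Gamma_d;A)\ge\sqrt{d-1}-w(A)$.
- **(G4) Borell** [Bor85]. Let $g,g'$ have correlation $\cos\theta\ge0$, and suppose that $\mathbb P\{g\in A\}=\mathbb P\{g_1\le a\}$. Then
$$\mathbb P\{g\in A,\ g'\notin A\}\ge\mathbb P\{g_1\le a<g_1'\}=\frac1{2\pi}\int_0^\theta e^{-a^2/(1+\cos\phi)}\,d\phi.$$
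- **(G5) Nelson** [Nel73]. If $g,g'$ have correlation at most $1/2$ in absolute value, then $\mathbb Ef_1(g)f_2(g')\le\|f_1\|_{3/2}\|f_2\|_{3/2}$.
- **(G6) Brenier–McCann** [McC95]. Every compactly supported probability measure is the law of $\nabla\psi(g)$ for some finite convex function $\psi$. Almost surely, $\nabla\psi(g)$ maximizes $g\cdot t-\psi^*(t)$, where $\psi^*$ is the convex conjugate.
- **(G7) Latała** [Lat05]. Under Model 2.1, a $d\times D$ matrix satisfies $\mathbb E\|\Pi\|\le C\nu\sqrt{d+D}$.

**Fact A.2 (Frostman's Lemma** [Mat95, Ch. 8]**).** For compact $A\subset\mathbb R^D$ and $s\ge1$, let $\mathcal H^s(A)$ be the infimum of $\sum r_i^s$ over countable covers by balls of radii $r_i$. If this number is positive, then $A$ carries a probability measure with $\mu(B(y,r))\le C^sr^s/\mathcal H^s(A)$ for all $y$ and $r$. The constant $C$ is absolute.

**Fact A.3 (Estimates of Oymak & Tropp).** Let $\Pi$ be as in Lemma 9.2. By [OT18, Lem. 15.1 and Fact B.2], there is a matrix $\Phi$ with independent standardized entries, bounded by $2D^{1/100}$, such that $\|\Pi-\Phi\|=o(\sqrt D)$ in probability.

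For each index set $J$ of size $\lceil D^{4/5}\rceil$, put
$$T_J=\{t\in T:|t_j|\le|J|^{-1/2}\text{ for all }j\notin J\}.$$
These sets cover $T$, and we ignore the empty ones. Let $\Psi$ agree with $\Phi$ on the columns in $J$ and with an independent standard normal matrix $\Gamma$ elsewhere. With these parameters, [OT18, Props. 11.1, 12.2, 13.1 and Fact B.1] give the following, uniformly in $T$ and $J$.

- $\sigma_{\min}^2(\Phi;T)=\mathbb E\sigma_{\min}^2(\Phi;T)+o(D)$ in probability.
- $\mathbb E\sigma_{\min}^2(\Phi;T)=\min_J\mathbb E\sigma_{\min}^2(\Phi;T_J)+o(D)$.
- $\mathbb E\sigma_{\min}^2(\Phi;T_J)=\mathbb E\sigma_{\min}^2(\Psi;T_J)+o(D)$.
- The largest deviation of a singular value of $\Phi_J$ or $\Gamma_J$ from $\sqrt k$ is $o(\sqrt D)$ in $L^2$.
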